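# Topological invariance of helicity on the three-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a volume-preserving $C^1$ vector field on $S^3$. We show that its helicity is unchanged when its flow is conjugated by a homeomorphism preserving volume and orientation. No assumption is made on the zeros of $X$. This answers Arnold's question on the topological invariance of helicity for $S^3$, and for compactly supported fields on $\mathbb R^3$. The proof replaces the flux form of $X$ by a weighted link of long orbits, and recovers the helicity from the failure of the Upsilon invariant of this link to be linear in the weight.

**Contents**

1. Introduction
2. Weighted links and the Upsilon invariant
3. Cables of polygonal cycles
4. Helicity as an asymptotic link invariant
5. Conjugate flows

A. Extension of Upsilon to links

## 1 Introduction

This paper concerns the behaviour of helicity under changes of coordinates that are only continuous.

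Let $X$ be a vector field on $S^3$ preserving a volume form $\mu$. Its flux form $\omega=i_X\mu$ is closed, and its *helicity* is

$$\mathcal H(\omega)=\int_{S^3}\alpha\wedge\omega,\qquad d\alpha=\omega .$$

This number is invariant under volume-preserving diffeomorphisms. Arnold [Ar74] identified it with the average asymptotic linking number of two orbits, and asked whether it is also invariant under volume-preserving *homeomorphisms*; see also [AK98, Ch. III] and [Gh07]. His theorem does not decide this. Orbits must be closed by short arcs before they can be linked, and a homeomorphism may wind these arcs arbitrarily often around the neighbouring strands.

Gambaudo and Ghys [GG97] proved invariance for suspensions of area-preserving maps of the disc. Müller and Spaeth [MS13] obtained results for fields preserving a regular contact form. The strongest earlier result known to us is due to Edtmair and Seyfaddini [ES25]. Using the algebraic structure of groups of area-preserving homeomorphisms, they prove invariance for exact fields *without zeros* on closed 3-manifolds. This hypothesis excludes a nonempty open set of fields on $S^3$, as well as every compactly supported field on $\mathbb R^3$.

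Our main result is Theorem 5.2, which proves invariance on $S^3$ for all $C^1$ fields, with arbitrary zero sets. In Corollary 5.3 we deduce it for compactly supported fields on $\mathbb R^3$, for fields on a ball that are tangent to the boundary, and for finite quotients of $S^3$. The proof is independent of [ES25]. Other 3-manifolds are not treated.

Our approach resembles a principle used by Diez, Janssens, Neeb and Vizman [DJNV21]. They represent a homology class by a *weighted submanifold* and apply the hat product of differential characters to it. Regular and singular representatives then yield two forms of the same Lichnerowicz class. Helicity fits this framework. If $\chi$ is the character on $S^3$ with curvature $k\omega$, then the hat product of $\chi$ with itself is a circle-valued function on $C^\infty(S^3,S^3)$, with value $\exp(2\pi i k^2\mathcal H(\omega))$ at the identity. A singular representative is a link $L$ with a weight $t$ such that the current $tL$ approximates $k\omega$. Homeomorphisms cannot be applied to forms, but they can be applied to weighted links.

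The self-product of a singular representative depends on a framing, so we need a substitute for it. We use

$$Q_t(L)=2\bigl(\upsilon_{2t}(L)-2\upsilon_t(L)\bigr),$$

where $\upsilon_t$ extends the knot invariant $\Upsilon(t)$ of Ozsváth, Stipsicz and Szabó [OSS17] to links. It has two properties.

1. If $L$ consists of well distributed closed-up orbits of total duration proportional to $T$, then $k^{-2}Q_{k/T}(L)$ is close to $\mathcal H(\omega)$ for $T\gg k\gg1$ (Theorem 4.2).
2. Inserting *any* braid on $m\le 1/t$ strands changes $Q_t$ by $O(tm)$ (Proposition 2.5).

The closing arcs interact with only $o(T)$ strands. By the second property, $Q_{k/T}$ does not see what a homeomorphism does to them.

Several ingredients have precedents. Asymptotic knot invariants were related to helicity in [GG01] and [Ba11], under hypotheses on the zeros. A quadratic dependence on the parameter appears for Levine–Tristram signatures in [GG05]. The linearity of $\Upsilon$ on braids with few strands is due to Feller and Krcatovich [FK17]; see also [FH19]. Recovering a smooth invariant as a limit of robust Floer-theoretic ones is the strategy used for the Calabi invariant in [CHMSS22]. The coarsening in §4.2 is a discrete form of the Federer–Fleming deformation [FF60].

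**Notation.** We regard $S^3$ as the unit sphere in $\mathbb R^4$, with the Euclidean distance. Diagrams are drawn using a fixed identification $S^3\setminus\{\infty\}=\mathbb R^3$ by stereographic projection, followed by vertical projection to $\mathbb R^2$. Links are oriented and piecewise $C^1$, and $\sqcup$ denotes split union. We put $\kappa_t=t/2-t^2/4$.

## 2 Weighted links and the Upsilon invariant

We use the following facts about the real-valued knot invariant $\Upsilon_K(t)$, for $0\le t\le1$.

**(U1)** It is additive under connected sum and changes sign under mirror image. If $K$ and $K'$ cobound a smooth connected oriented surface of genus $g$ in $S^3\times[0,1]$, then $|\Upsilon_K(t)-\Upsilon_{K'}(t)|\le tg$ [OSS17, §1].

**(U2)** For $2i/n\le t\le(2i+2)/n$, the torus knot $T(n,n+1)$ has $\Upsilon(t)=-i(i+1)-\frac12n(n-1-2i)t$ [OSS17, Prop. 6.3].

**(U3)** For coprime $0<a<b$, one has $\Upsilon_{T(a,b)}=\Upsilon_{T(a,b-a)}+\Upsilon_{T(a,a+1)}$ [FK17, Prop. 2.2].

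All implied constants in this section are absolute.

### 2.1 Exchange of tangles

An *elementary move* is an oriented saddle move, or the creation or deletion of a split unknot. The following statement is proved in Appendix A.

**Proposition 2.1.** *For each $t\in[0,1]$ there is a real-valued link invariant $\upsilon_t$ that equals $\Upsilon(t)$ on knots, is additive under split union, and changes by at most $2t$ under an elementary move.*

We fix such invariants. They vanish on unlinks. The next lemma says that the effect of changing a tangle hardly depends on its surroundings.

**Lemma 2.2.** *Let $\tau,\tau'$ be tangles in a ball, and let $\sigma,\tilde\sigma$ be tangles in its complement, all with the same $2m$ endpoints and with compatible orientations. Then*

$$\bigl|\upsilon_t(\tau\cup\sigma)-\upsilon_t(\tau'\cup\sigma)-\upsilon_t(\tau\cup\tilde\sigma)+\upsilon_t(\tau'\cup\tilde\sigma)\bigr|\le4tm .$$

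*Proof.* Draw each link as two boxes joined by $2m$ parallel strands in a horizontal plane. Rotate $\tau'\cup\tilde\sigma$ by $\pi$ about the horizontal axis perpendicular to these strands, and place it above $\tau\cup\sigma$. Corresponding strands now lie above each other and have opposite orientations. One saddle move on each pair produces $(\tau\cup\tilde\sigma)\sqcup(\tau'\cup\sigma)$. ∎

### 2.2 Torus links and closed braids

**Lemma 2.3.** *For all $a,b\ge1$ we have $\upsilon_t(T(a,b))=-\kappa_t\,ab+O(t(a+b))$. For the mirror image, the main term has the opposite sign.*

*Proof.* With $u=nt/2\in[i,i+1]$, formula (U2) reads

$$\Upsilon_{T(n,n+1)}(t)=-\kappa_tn^2+(u-i)(i+1-u).$$

The last term lies in $[0,u]$. Since $T(n,n)$ and $T(n,n+1)$ differ by $n-1$ saddle moves, we get $\upsilon_t(T(n,n))=-\kappa_tn^2+O(tn)$.

For $b\ge a$, the link $T(a,b)$ arises from $T(a,b-a)$ by inserting a full twist on $a$ strands. Lemma 2.2 gives

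$$\upsilon_t(T(a,b))=\upsilon_t(T(a,b-a))-\kappa_ta^2+O(ta).$$

Now use $T(a,b)=T(b,a)$ and run the Euclidean algorithm. It cuts an $a\times b$ rectangle into squares whose sides $n_j$ satisfy $\sum n_j^2=ab$ and $\sum n_j\le a+b$. The mirror image is treated in the same way. ∎

The next lemma is essentially contained in [FK17].

**Lemma 2.4.** *Let $\beta$ be a braid on $m$ strands with exponent sum $w$ and closure $\hat\beta$. For $t\le\min(1,2/m)$ we have $\upsilon_t(\hat\beta)=-tw/2+O(tm)$.*

*Proof.* Inserting a generator is a saddle move. After at most $m-1$ insertions, we may assume that $\hat\beta$ is a knot. For large $p$, the braid $\beta^{-1}(\sigma_1\cdots\sigma_{m-1})^{pm+1}$ is positive, of length $(pm+1)(m-1)-w$. There is thus a cobordism from $\hat\beta$ to $T(m,pm+1)$ whose genus is half this length. By (U2) and (U3), this torus knot has $\Upsilon(t)=-tpm(m-1)/2$. Hence (U1) yields

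$$\Upsilon_{\hat\beta}(t)\le-tw/2+t(m-1)/2 .$$

The lower bound follows by passing to the mirror image. ∎

### 2.3 Monotone moves

For $0\le t\le\frac12$, put $Q_t=2(\upsilon_{2t}-2\upsilon_t)$.

Let $B\subset S^3$ be a ball, identified by a chart with a convex body in $\mathbb R^3$. Suppose that two links agree outside the interior of $B$ and cross $\partial B$ transversally. Suppose also that each meets $B$ in $m$ arcs, and that one linear function has positive derivative along all these arcs. We then say that the links differ by a *monotone move of size $m$*.

**Proposition 2.5.** *If $tm\le1$, then a monotone move of size $m$ changes $Q_t$ by $O(tm)$.*

*Proof.* Regard the linear function as a height. Prolong the arcs of the first tangle by their tangent rays, forwards at the exit points and backwards at the entry points. By convexity the rays stay outside $B$. After a small perturbation they are disjoint.

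With these rays attached, both tangles become braids on $m$ strands between two distant horizontal planes. We can therefore complete them, by the same outer tangle, to closed braids. By Lemma 2.4, $Q_t=O(tm)$ on both closures, since the terms linear in $t$ cancel. Apply Lemma 2.2 at $t$ and at $2t$. ∎

## 3 Cables of polygonal cycles

A *generic graph* is a finite graph embedded in $\mathbb R^3$ with the following properties. Its edges are circular arcs in non-vertical planes. Its projection has only transverse double points, none of them at a vertex. The edges at a vertex project to distinct directions.

Two edges of such a graph cross at most four times in the projection. The shortest geodesics joining a generic finite subset of $S^3$ form a generic graph.

Let $c=\sum n_ee$ be an integral 1-cycle on a generic graph. Its *writhe* is

$$\operatorname{wr}(c)=\sum\pm\,n_en_{e'},$$

where the sum runs over all crossings, with their signs, and $e,e'$ are the edges that cross. This is a quadratic form in $c$. For cycles with disjoint supports,

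$$\operatorname{wr}(c+c')=\operatorname{wr}(c)+\operatorname{wr}(c')+2\operatorname{lk}(c,c').\tag{1}$$

The *cable* $L(c)$ is the following link. Replace each edge by $|n_e|$ horizontally displaced parallel copies, oriented according to the sign of $n_e$. Near each vertex, join the incoming strands to the outgoing ones without crossings in the projection. This is possible because $c$ is a cycle. We fix a rule for doing so that depends only on the germ of $c$ at the vertex. Put

$$\delta_t(c)=\upsilon_t(L(c))+\kappa_t\operatorname{wr}(c).$$

Since $2\kappa_t-\kappa_{2t}=t^2/2$, we have

$$Q_t(L(c))=t^2\operatorname{wr}(c)+2\delta_{2t}(c)-4\delta_t(c).\tag{2}$$

**Proposition 3.1.** *Let $c,c'$ be cycles on one generic graph, and let $B$ be a closed round ball in $S^3$, or all of $S^3$. Suppose that $c-c'$ is supported in $B$. Suppose that at most $N$ edges of $c$ and $c'$ meet $B$, with total absolute multiplicity at most $m$. Then, for all $t\in[0,1]$,*

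$$|\operatorname{wr}(c)-\operatorname{wr}(c')|\le C_Nm^2,\qquad|\delta_t(c)-\delta_t(c')|\le C_N\,tm,$$

*where $C_N$ depends only on $N$.*

*Proof.* First suppose that $c$ has at most $N$ edges altogether, of total multiplicity at most $m$. Then $|\operatorname{wr}(c)|\le4m^2$. At a crossing of two edges, $L(c)$ contains a block in which $a$ parallel strands pass over $b$ others. This block is a braid whose closure is $T(a,b)$ or its mirror image.

Replace the blocks one at a time by trivial braids. By Lemmas 2.2 and 2.3, a block of sign $\pm$ contributes $\mp\kappa_tab+O(tm)$ to $\upsilon_t$. After at most $4N^2$ replacements the diagram has no crossings, so it represents an unlink. Hence $|\delta_t(c)|\le C_Ntm$. This settles the case $B=S^3$.

Otherwise, enlarge $B$ slightly so that $\partial B$ avoids the vertices and is transverse to the edges. Cut off $c$ and $c'$ just outside $B$. Join the loose ends to a single new vertex by generic circular arcs outside $B$. This gives cycles $\tilde c,\tilde c'$ with $O(N)$ edges and total multiplicity $O(m)$, to which the first part applies. By Lemma 2.2,

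$$\upsilon_t(L(c))-\upsilon_t(L(c'))=\upsilon_t(L(\tilde c))-\upsilon_t(L(\tilde c'))+O(tm).$$

The cycles $c-c'=\tilde c-\tilde c'$ and $c-\tilde c$ are separated by a sphere, so their linking number vanishes. As $\operatorname{wr}$ is quadratic, (1) gives

$$\operatorname{wr}(c)-\operatorname{wr}(c')=\operatorname{wr}(\tilde c)-\operatorname{wr}(\tilde c').$$

Both estimates follow. ∎

We call such a change a *local move of size $m$*. In all applications, $N$ will be bounded by a fixed constant.

## 4 Helicity as an asymptotic link invariant

A *conservative field* is a pair $(X,\mu)$, where $X$ is a $C^1$ vector field on $S^3$ and $\mu$ is an invariant measure with bounded density such that $\mu\{X=0\}=0$. The last condition is only a convention: if $X$ preserves a volume form, we restrict the volume to $\{X\neq0\}$.

The form $\omega=i_X\mu$ is bounded and weakly closed, so it is exact. Its helicity is defined using the coexact primitive. This primitive is given by a compact operator on $L^2$. Consequently, $\mathcal H$ is weakly continuous on $L^2$-bounded sets of exact 2-forms.

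**Definition 4.1.** An *approximating sequence* for $(X,\mu)$ consists of numbers $T_n\to\infty$ and links $L_n\subset\{X\ne0\}$. Each $L_n$ is parametrized by a $C^1$ embedding $\gamma_n$ of a finite union of circles, with time parameter $s$, and we require:

(i) $|\dot\gamma_n-X(\gamma_n)|\le\varepsilon_n|X(\gamma_n)|$, where $\varepsilon_n\to0$;

(ii) the measures $T_n^{-1}(\gamma_n)_*ds$ converge weakly to $\mu$.

**Theorem 4.2.** *For every approximating sequence of a conservative field $(X,\mu)$,*

$$\lim_{k\to\infty}\ \limsup_{n\to\infty}\ \bigl|k^{-2}Q_{k/T_n}(L_n)-\mathcal H(i_X\mu)\bigr|=0 .$$

The proof occupies the rest of this section. The statement is unaffected by a linear change of time. We may thus assume that $|X|\le1$ and that $X\colon S^3\to\mathbb R^4$ is 1-Lipschitz.

Let $\eta$ be a small power of two, let $n$ be large in terms of $\eta$, and drop the index $n$. Constants denoted by $C$ or $O(\cdot)$ may depend on $(X,\mu)$, but not on $\eta$, $n$ or $t$.

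### 4.1 From orbits to a polygonal cycle

We work at the variable scale

$$r(x)=\eta|X(x)|,$$

which is an $\eta$-Lipschitz function. We may assume $\varepsilon_n\le\eta$. If $p=\gamma(s_0)$ and $|s-s_0|\le2\eta$, then Gronwall's inequality gives

$$|\gamma(s)-p|\le3r(p),\qquad|\dot\gamma(s)-X(p)|\le5\eta|X(p)|.\tag{3}$$

In particular, every component has period greater than $2\eta$. Subdivide the parameter circles at times $s_i$, with gaps in $[\eta,2\eta]$. We call the points $p_i=\gamma(s_i)$ *samples*, and write $i+1$ for the successor of $i$ on its circle.

By (ii) and the boundedness of the density of $\mu$, we have, for large $n$,

$$\#\{\text{samples}\}\le CT/\eta,\qquad\#\{\text{samples in any ball of radius }\eta\}\le CT\eta^2.\tag{4}$$

Consider the dyadic subcubes of $a+[-4,4)^4$, where $a\in[0,2]^4$ will be chosen in §4.2. To each cube $D$ meeting $S^3$, assign a point $q(D)\in S^3$ at distance at most $3\operatorname{side}(D)$ from every point of $D$. Only finitely many of these points are used, and we take them in general position.

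Let $\epsilon>0$ be a small absolute constant, and assume $\eta\le\epsilon$. Let $\ell_i$ be the power of two in $(\epsilon r(p_i)/2,\epsilon r(p_i)]$. Let $q_i$ be the point assigned to the cube of side $\ell_i$ containing $p_i$. Define

$$c=\sum_i[q_i,q_{i+1}],$$

where $[q,q']=-[q',q]$ is the shortest geodesic and $[q,q]=0$.

**Lemma 4.3.** *There is a constant $C_0$ such that $|Q_t(L)-Q_t(L(c))|\le CtT/\eta$ whenever $t\le\frac12$ and $C_0\,tT\eta^2\le1$.*

*Proof.* Let $\bar\gamma$ be the piecewise geodesic curve with $\bar\gamma(s_i)=q_i$. By (3), on $[s_i,s_{i+1}]$ we have

$$|\bar\gamma-\gamma|\le C_1\epsilon\,r(p_i),\qquad|\dot{\bar\gamma}-X(p_i)|\le C_1\epsilon|X(p_i)|,\tag{5}$$

where $C_1$ is absolute and independent of $\epsilon$. For small $\epsilon$, the directions of all steps into or out of a vertex $q$ therefore lie in a narrow cone about $X(q)$. In particular, no step is degenerate and no edge is traversed in both directions.

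*Step 1: reconnecting at the vertices.* At each vertex $q$, choose an affine function $v$ on $\mathbb R^3$ that vanishes at $q$, increases along all edges at $q$, and has nonzero vertical derivative. In the coordinates $(x,y,v)$, take a small cylinder about $q$ which the edges cross through its side. We take the cables thin compared with these cylinders.

The strands of $L(c)$ enter the cylinder at $v<0$ and leave it at $v>0$. Their projections inside it are disjoint, so an isotopy of their heights makes $v$ increase along each of them.

Replace these arcs by straight chords in general position, joining the strands in the order prescribed by $\bar\gamma$. This is a monotone move of size $\#\{i:q_i=q\}$. Doing it at every vertex gives a link $L^*$. If the cylinders are small enough, $L^*$ has a parametrization $\gamma^*$ satisfying (5), with a larger absolute constant $C_1$. By (4), the moves have size $O(T\eta^2)$ and total size $O(T/\eta)$.

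*Step 2: interpolating.* Let $\psi_i$ be the piecewise linear function of $s$ that equals $1$ at $s_i$ and $0$ at the other subdivision times. Enumerate the vertices, and let $\lambda_j$ be the sum of those $\psi_i$ for which $q_i$ is among the first $j$ vertices. Let $\gamma^{(j)}$ be the radial projection to $S^3$ of

$$(1-\lambda_j)\gamma+\lambda_j\gamma^* .$$

Since $|\dot\lambda_j|\le1/\eta$, these curves satisfy (5) too, after one more increase of $C_1$. We now fix $\epsilon$ so that $C_1\epsilon<1/10$.

At each stage, perturb the curve slightly on the parameter intervals just changed, so that it becomes embedded, and retain this perturbation at later stages. We obtain a sequence of links from $L$ to a link isotopic to $L^*$.

Let $q$ be the $j$-th vertex. The curves $\gamma^{(j-1)}$ and $\gamma^{(j)}$ differ only within distance $5r(q)$ of $q$. Any step of either curve that comes within $6r(q)$ of $q$ belongs to a sample within $11r(q)$ of $q$. Let $n_q$ be the number of samples in this larger ball.

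For these samples, $|X(p_i)-X(q)|\le11\eta|X(q)|$. Thus the function $\langle X(q),\cdot\rangle$ increases along both curves in the ball of radius $6r(q)$. Their length in that ball is $O(n_qr(q))$. By the coarea formula and Sard's theorem, some sphere about $q$, of radius between $5r(q)$ and $6r(q)$, meets them transversally in $O(n_q)$ points. Using orthogonal projection to $T_qS^3$ as a chart, we see that the two links differ by a monotone move of size $O(n_q)$.

By (4), $n_q=O(T\eta^2)$. A sample $p_i$ is counted only for vertices whose cubes have side comparable to $r(p_i)$ and lie within $O(r(p_i))$ of $p_i$. There are boundedly many such cubes, so $\sum_qn_q=O(T/\eta)$. Proposition 2.5, applied to all moves of both steps, proves the lemma. ∎

### 4.2 Coarsening

The scale $r$ degenerates at the zeros of $X$. We deal with this by contracting $c$ one dyadic scale at a time, and showing that an average step of $c$ incurs a cost at only boundedly many scales.

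For a power of two $\ell\le8$, let $D_i(\ell)$ be the cube of side $\max(\ell,\ell_i)$ containing $p_i$. Put

$$c_\ell=\sum_i\bigl[q(D_i(\ell)),\,q(D_{i+1}(\ell))\bigr].$$

Then $c_\ell=c$ for small $\ell$, and $c_8=0$. The cycle $c_\eta$ involves only cubes of side $\eta$.

**Lemma 4.4.** *For a suitable choice of $a$, and all $t\in[0,1]$,*

$$|\delta_t(c)|\le CtT/\eta,\qquad|\operatorname{wr}(c)-\operatorname{wr}(c_\eta)|\le CT^2\eta .$$

*Proof.* To pass from $c_\ell$ to $c_{2\ell}$, take the cubes $D=D_i(\ell)$ of side $\ell$ one at a time, and move the vertex $q(D)$ to the point assigned to the parent of $D$. At every stage, the $j$-th step lies within $C\max(\ell,r(p_j))$ of $p_j$.

If $D=D_i(\ell)$ has side $\ell$, then $r(p_i)\le2\ell/\epsilon$. So the move takes place in a ball $B$ of radius $C\ell$ about $q(D)$. If the $j$-th step meets $B$, before or after the move, then $|p_j-p_i|\le C(\ell+r(p_j))$. Since $r$ is $\eta$-Lipschitz and $\eta$ is small, it follows that

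$$r(p_j)\le C_2\ell,\qquad|p_j-q(D)|\le C_2\ell\tag{6}$$

for a constant $C_2$. The endpoints of this step therefore belong to cubes near $D$ with sides between $\ell$ and $C\ell$. There are boundedly many such cubes, so we have a local move with bounded $N$. Let $m_D$ be its size.

Call a pair $(j,\ell)$ *active* if $r(p_j)\le C_2\ell$ and $D_j(\ell)\ne D_{j+1}(\ell)$. A step with $D_j(\ell)=D_{j+1}(\ell)$ is degenerate throughout the passage from $c_\ell$ to $c_{2\ell}$. Thus only active pairs contribute to the sizes $m_D$. By (6), each contributes to boundedly many of them.

Choose $a$ uniformly at random. If $(j,\ell)$ is active, then one of the following holds.

- We have $\ell<\max(\ell_j,\ell_{j+1})$. Then $r(p_j)/C_2\le\ell\le r(p_j)$, which allows only boundedly many values of $\ell$.
- The points $p_j$ and $p_{j+1}$ lie in different cubes of side $\ell$. By (3), this has probability at most $Cr(p_j)/\ell$.

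These probabilities have a bounded sum over the dyadic $\ell\ge r(p_j)/C_2$. By (4), the expected number of active pairs is $O(T/\eta)$. Hence, for some $a$,

$$\sum_Dm_D\le CT/\eta,$$

where the sum runs over all scales. Since $\delta_t(c_8)=0$, Proposition 3.1 gives the first estimate.

For $\ell<\eta$, (4) and (6) give $m_D\le CT\eta^2$. The sum of $m_D^2$ over these scales is therefore $O(T^2\eta)$, and Proposition 3.1 gives the second estimate. ∎

### 4.3 Writhe and helicity

**Lemma 4.5.** *We have $\lim_{\eta\to0}\limsup_{n\to\infty}\bigl|T^{-2}\operatorname{wr}(c_\eta)-\mathcal H(\omega)\bigr|=0$.*

*Proof.* The cycle $c_\eta$ has $O(\eta^{-3})$ vertices, and its edges have length $O(\eta)$. A ball of radius $O(\eta)$ meets boundedly many edges, of total multiplicity $O(T\eta^2)$.

Let $SU(2)$ act on $S^3$ by left translations. Let $g$ move points by at most $2\eta$, and suppose that $gc_\eta$ is disjoint from $c_\eta$, as it is for almost every $g$. Perturb the vertices of $gc_\eta$ into general position, obtaining a cycle $c'$.

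Now move the vertices of $c'$ back to those of $c_\eta$, one at a time. This turns $c'$ into $c_\eta$, and $c_\eta-c'$ into $0$, by $O(\eta^{-3})$ local moves of size $O(T\eta^2)$. By Proposition 3.1, both $\operatorname{wr}(c')-\operatorname{wr}(c_\eta)$ and $\operatorname{wr}(c_\eta-c')$ are $O(T^2\eta)$. With (1), we find

$$\operatorname{lk}(c_\eta,gc_\eta)=\operatorname{wr}(c_\eta)+O(T^2\eta).\tag{7}$$

Let $\rho\le C\eta^{-3}$ be a smooth probability density on $SU(2)$, supported within distance $\eta$ of the identity. Define a closed 2-form $\omega_\eta$ by requiring that, for all smooth 1-forms $\beta$,

$$\int\beta\wedge\omega_\eta=\frac1T\int\rho(g)\Bigl(\int_{gc_\eta}\beta\Bigr)dg .$$

The length of $c_\eta$ in a ball of radius $\eta$, counted with multiplicity, is $O(T\eta^3)$. So $\|\omega_\eta\|_\infty\le C$.

Linking numbers and helicity are given by the same integral kernel, which is $O(\operatorname{dist}^{-2})$ [Vo03]. By Fubini's theorem and (7),

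$$\mathcal H(\omega_\eta)=T^{-2}\iint\rho(g)\rho(g')\operatorname{lk}(gc_\eta,g'c_\eta)\,dg\,dg'=T^{-2}\operatorname{wr}(c_\eta)+O(\eta).$$

For $g$ in the support of $\rho$, the cycle $gc_\eta-\gamma$ bounds a sum of $O(T/\eta)$ quadrilaterals, each of area $O(\eta^2)$. Hence

$$\int\beta\wedge\omega_\eta=\frac1T\int_\gamma\beta+O(\eta\|d\beta\|_\infty).$$

By (i) and (ii), the first term on the right tends to $\int\beta(X)\,d\mu=\int\beta\wedge\omega$. So $\omega_\eta$ converges weakly in $L^2$ to $\omega$ whenever $\eta\to0$ and $n\to\infty$, with $n$ large in terms of $\eta$. The weak continuity of $\mathcal H$ finishes the proof. ∎

*Proof of Theorem 4.2.* Given a large $k$, let $\eta$ be the largest power of two with $C_0k\eta^2\le1$, and put $t=k/T$. By Lemma 4.3, equation (2) and Lemma 4.4, for large $n$,

$$k^{-2}Q_t(L)=T^{-2}\operatorname{wr}(c)+O\Bigl(\frac1{k\eta}\Bigr)=T^{-2}\operatorname{wr}(c_\eta)+O(\eta).$$

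Since $\eta\to0$ as $k\to\infty$, the result follows from Lemma 4.5. ∎

## 5 Conjugate flows

Let $(X_1,\mu_1)$ and $(X_2,\mu_2)$ be conservative fields, with flows $\phi_1^s$ and $\phi_2^s$. We call them *conjugate* if there is an orientation-preserving homeomorphism $h$ of $S^3$ with $h_*\mu_1=\mu_2$ such that

$$h\circ\phi_1^s=\phi_2^s\circ h\qquad\text{for all }s$$

on some open invariant set $U$ of full $\mu_1$-measure.

### 5.1 Closing orbits for both flows

**Proposition 5.1.** *Conjugate conservative fields admit approximating sequences $(L_{1,n},T_n)$ and $(L_{2,n},T_n)$, with the same numbers $T_n$, such that for every $k>0$,*

$$Q_{k/T_n}(L_{1,n})-Q_{k/T_n}(L_{2,n})\longrightarrow0 .$$

*Proof.* We may assume $V=\mu_1(S^3)>0$. Fix a metric for the weak topology on measures, and let $\varepsilon>0$.

*Step 1: base points.* By Birkhoff's theorem, the time averages along the orbit of almost every $x$ converge to an invariant probability measure $\nu_x$. Moreover $\int\nu_x\,d\mu_1(x)=\mu_1$, and $x\in\operatorname{supp}\nu_x$ almost everywhere.

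Almost every periodic point is a limit of periodic points on pairwise distinct orbits, with converging periods. To see this, push the restriction of $\mu_1$ to the periodic points forward under $x\mapsto(x,\operatorname{period}(x))$. Almost every point maps into the support of the image, and single orbits are null sets.

By the law of large numbers, we can choose points $x_1,\dots,x_N\in U$ with these properties, on distinct nonconstant orbits, such that $\frac VN\sum_b\nu_{x_b}$ is within $\varepsilon$ of $\mu_1$.

*Step 2: flow boxes.* For each non-periodic $x_a$, choose a small transverse disc $\Delta_a$ with centre $x_a$. The map $(u,s)\mapsto\phi_1^s(u)$ identifies $\Delta_a\times[-3,3]$ with a flow box $B_a\subset U$. We take these boxes disjoint from each other and from the periodic base orbits. An invariant probability measure gives no mass to a non-periodic orbit. So, after shrinking the discs,

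$$\sum_{a,b}\nu_{x_b}(B_a)<\varepsilon .\tag{8}$$

Next choose a disc $\Delta_a'\subset h(U)$ transverse to $X_2$, with centre $h(x_a)$. We take it so small that $\phi_2$ embeds $\Delta_a'\times[-1,1]$, and that in the coordinates of $B_a$ we have

$$h^{-1}(w)=(e(w),f(w)),\qquad e(w)\in\operatorname{int}\Delta_a,\quad|f(w)|<\tfrac12$$

for $w\in\Delta'_a$. Then

$$h^{-1}(\phi_2^s(w))=(e(w),\,s+f(w))\qquad(|s|\le1).\tag{9}$$

The continuous map $e$ is injective, because distinct points of $\Delta'_a$ are not joined by an orbit segment of duration less than $1$.

*Step 3: the links.* Let $S$ be large, and put $T=NS/V$.

For a periodic $x_a$ of period $P$, include in $L_1$ a collection of $\lfloor S/P\rfloor$ distinct periodic orbits. We choose them so that their initial points and periods tend uniformly to $x_a$ and $P$ as $S\to\infty$. Include their images under $h$ in $L_2$.

Now let $x_a$ be non-periodic. Since $x_a\in\operatorname{supp}\nu_{x_a}$ and the time averages converge, the orbit of $h(x_a)$ returns to any prescribed neighbourhood of the centre of $\Delta_a'$ at some time $S+o(S)$. Let $w_a\in\Delta'_a$ be this return point.

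For $L_2$, follow this orbit from $h(x_a)$ to $\phi_2^{-1}(w_a)$. Close it by the arc $s\mapsto\phi_2^s(w(s))$, $-1\le s\le0$, where $w(\cdot)$ is a path in $\Delta'_a$ from $w_a$ to the centre. We take this path to be $C^1$, constant near its ends, and disjoint from the finitely many other strands through the disc.

For $L_1$, follow the orbit of $x_a$ to $(e(w_a),-1)\in B_a$, and close it in the same way by a path in $\Delta_a$.

If the prescribed neighbourhoods are small enough, both links satisfy condition (i) of Definition 4.1 with error $\varepsilon$. As $S\to\infty$, their time measures divided by $T$ converge to $\frac VN\sum_b\nu_{x_b}$ and to its image under $h$, respectively.

Let $m_a$ be the number of strands of $L_1$ in $B_a$. By (8), for large $S$,

$$\sum_am_a\le\varepsilon S\le\varepsilon VT .\tag{10}$$

*Step 4: comparison.* The topological link $h^{-1}(L_2)$ agrees with $L_1$ outside the boxes. Inside $B_a$, all its strands are vertical except the one containing the closing arc.

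Extend $f\circ e^{-1}$ to a continuous function $F\colon\Delta_a\to[-\frac12,\frac12]$ that vanishes near $\partial\Delta_a$. Choose a function $\zeta$ on $[-3,3]$ that equals $1$ on $[-1,1]$, vanishes near $\pm3$, and satisfies $|\zeta'|\le1$. Then

$$(u,s)\longmapsto(u,\,s+F(u)\zeta(s))$$

is a homeomorphism of $B_a$. It preserves every vertical line and is the identity near $\partial B_a$. By (9), its inverse takes the exceptional strand to the graph of a continuous path $u\colon[-3,3]\to\operatorname{int}\Delta_a$. This path is $e(w(s))$ on $[-1,0]$, and is constant before and after.

The path $u$ stays at positive distance from the other strands. Approximate it uniformly by a smooth path $\tilde u$ that agrees with it near the ends. If the approximation is close enough, the two graphs are related by the homeomorphism

$$(y,s)\longmapsto\bigl(y+\xi(|y-u(s)|)\,(\tilde u(s)-u(s)),\ s\bigr),$$

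where $\xi$ is a fixed narrow bump function with $\xi(0)=1$. This homeomorphism fixes the other strands.

We have thus found an orientation-preserving homeomorphism of $S^3$ taking $L_2$ to a $C^1$ link $L_1'$. Tame links related in this way are isotopic [Mo54]. Moreover, $L_1'$ differs from $L_1$ by one monotone move of size at most $m_a$ in each box. If $k\varepsilon V\le1$ and $T\ge2k$, then Proposition 2.5 and (10) give

$$|Q_{k/T}(L_1)-Q_{k/T}(L_2)|\le Ck\varepsilon V .$$

It remains to let $\varepsilon\to0$, choosing $S$ sufficiently large each time. ∎

### 5.2 Invariance of helicity

**Theorem 5.2.** *Conjugate conservative fields have the same helicity. In particular, let $X_1,X_2$ be $C^1$ vector fields on $S^3$ preserving a volume form $\mu$. If their flows are conjugate by a homeomorphism that preserves $\mu$ and the orientation, then*

$$\mathcal H(i_{X_1}\mu)=\mathcal H(i_{X_2}\mu).$$

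*Proof.* Apply Theorem 4.2 to the two sequences of Proposition 5.1, letting first $n\to\infty$ and then $k\to\infty$. For the second assertion, note that a conjugacy maps rest points to rest points. It therefore matches the restrictions of $\mu$ to $\{X_1\ne0\}$ and $\{X_2\ne0\}$. ∎

**Corollary 5.3.** *Helicity is invariant under conjugation by homeomorphisms preserving volume and orientation, within each of the following classes of divergence-free $C^1$ vector fields:*

*(i) compactly supported fields on $\mathbb R^3$;*

*(ii) fields on a smoothly embedded closed ball in $\mathbb R^3$ that are tangent to its boundary;*

*(iii) fields on a closed oriented 3-manifold covered by $S^3$.*

*Proof.* In case (i), extend the fields by zero to $S^3$, and let the homeomorphism fix $\infty$. In case (ii), extend the fields arbitrarily as $C^1$ fields, extend the homeomorphism over the complementary ball by coning, and let $U$ be the interior of the given ball. In both cases, take for $\mu_j$ the Lebesgue measure on the set where the original field $X_j$ is nonzero. This gives conjugate conservative fields with the original helicities.

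In case (iii), lift the fields and the conjugacy to $S^3$. Both helicities are multiplied by the degree of the covering. ∎

### 5.3 Outlook

The essential use of the ambient sphere is in Proposition 2.1. For an arbitrary closed oriented 3-manifold $Y$, the argument of Appendix A would apply to null-homologous links if a bound of the form (U1) were available for surfaces in $Y\times[0,1]$ joining knots contained in a ball. Sections 3 and 4 would also have to be rewritten without a global projection. We have not carried this out, and make no claim about fields with zeros on such manifolds.

## A Extension of Upsilon to links

*Proof of Proposition 2.1.* Let $d(L,L')$ be the least number of elementary moves relating two links. It is finite, and $d(L\sqcup M,L'\sqcup M)\le d(L,L')$. For a split union of knots $L$, let $\Upsilon_L$ be the sum of $\Upsilon(t)$ over its components. We claim that any two split unions of knots satisfy

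$$|\Upsilon_L-\Upsilon_{L'}|\le2t\,d(L,L').\tag{11}$$

A sequence of moves traces out a surface in $S^3\times[0,1]$. It suffices to treat each connected component separately, since its two ends are again split unions of knots.

Suppose that a component has $s$ saddles, genus $g$ and $b$ boundary circles. Then $2g+b\le s+2$. If $s=0$, the component is a concordance, a disc or a sphere, and contributes nothing. If $s\ge1$, attach bands to turn each end into the connected sum of its knots. At an empty end, we introduce an unknot by removing a disc. The result is a connected cobordism between knots, of genus at most $s+1\le2s$. Now (11) follows from (U1).

Let $G$ be the Grothendieck group of links under split union. Write $pL$ for the split union of $p$ copies of $L$, and put

$$\|[L]-[L']\|=\lim_{p\to\infty}\frac{d(pL,pL')}p .$$

The limit exists by subadditivity. It does not change when a link $M$ is added to both $L$ and $L'$. Indeed, the same copy of $pM$ can be used $j$ times in succession, so

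$$d(jpL,jpL')\le j\,d\bigl(p(L\sqcup M),p(L'\sqcup M)\bigr)+2d(pM,\emptyset).$$

We therefore obtain a seminorm on $G\otimes\mathbb Q$, with $\|[L]-[L']\|\le d(L,L')$.

By (11), $\Upsilon$ defines a real-valued $\mathbb Q$-linear functional on the span of the knots, bounded by $2t\|\cdot\|$. The Hahn–Banach theorem, whose proof applies verbatim to real-valued functionals on rational vector spaces, extends it to $G\otimes\mathbb Q$ with the same bound. This extension is the required invariant $\upsilon_t$. ∎

## References

[Ar74] V. I. Arnold, *The asymptotic Hopf invariant and its applications* (1974), English translation in Selecta Math. Soviet. 5 (1986), 327–345

[AK98] V. I. Arnold and B. A. Khesin, "Topological Methods in Hydrodynamics," Applied Mathematical Sciences 125, Springer, 1998

[Ba11] S. Baader, *Asymptotic concordance invariants for ergodic vector fields*, Comment. Math. Helv. 86 (2011), 1–12

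[CHMSS22] D. Cristofaro-Gardiner, V. Humilière, C. Y. Mak, S. Seyfaddini and I. Smith, *Quantitative Heegaard Floer cohomology and the Calabi invariant*, Forum Math. Pi 10 (2022), e27

[DJNV21] T. Diez, B. Janssens, K.-H. Neeb and C. Vizman, *Central extensions of Lie groups preserving a differential form*, Int. Math. Res. Not. (2021), 3794–3821

[ES25] O. Edtmair and S. Seyfaddini, *A universal extension of helicity to topological flows*, preprint, 2025

[FF60] H. Federer and W. H. Fleming, *Normal and integral currents*, Ann. of Math. 72 (1960), 458–520

[FH19] P. Feller and D. Hubbard, *Braids with as many full twists as strands realize the braid index*, J. Topol. 12 (2019), 1069–1092

[FK17] P. Feller and D. Krcatovich, *On cobordisms between knots, braid index, and the Upsilon-invariant*, Math. Ann. 369 (2017), 301–329

[GG97] J.-M. Gambaudo and É. Ghys, *Enlacements asymptotiques*, Topology 36 (1997), 1355–1379

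[GG01] J.-M. Gambaudo and É. Ghys, *Signature asymptotique d'un champ de vecteurs en dimension 3*, Duke Math. J. 106 (2001), 41–79

[GG05] J.-M. Gambaudo and É. Ghys, *Braids and signatures*, Bull. Soc. Math. France 133 (2005), 541–579

[Gh07] É. Ghys, *Knots and dynamics*, in "International Congress of Mathematicians, Madrid 2006," Vol. I, Eur. Math. Soc., 2007, 247–277

[Mo54] E. E. Moise, *Affine structures in 3-manifolds VIII: Invariance of the knot-types; local tame imbedding*, Ann. of Math. 59 (1954), 159–170

[MS13] S. Müller and P. Spaeth, *Helicity of vector fields preserving a regular contact form and topologically conjugate smooth dynamical systems*, Ergodic Theory Dynam. Systems 33 (2013), 1550–1583

[OSS17] P. Ozsváth, A. Stipsicz and Z. Szabó, *Concordance homomorphisms from knot Floer homology*, Adv. Math. 315 (2017), 366–426

[Vo03] T. Vogel, *On the asymptotic linking number*, Proc. Amer. Math. Soc. 131 (2003), 2289–2297
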